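\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[hmargin=2cm,vmargin=1.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,color,framed}
\definecolor{shadecolor}{rgb}{0.9,0.9,0.86}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\K{\mathbb{K}}
\def\T{\mathbb{T}}
\def\Mb{\overline{\mathcal M}}
\def\Lv{\Lambda^{\vee}}
\def\cL{\mathcal L}
\def\cO{\mathcal O}
\def\m{\mathfrak m}
\def\d{\mathrm d}
\def\e{\mathrm e}
\def\pa{\partial}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\res}{res}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Quintuple Hodge Integrals]{Quintuple Hodge Integrals: Lattice Walks, Quantum Curves and Mirror Symmetry}
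\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate in all genera the Hodge integrals of five Chern polynomials whose weights add up to zero, when one of the weights vanishes. The one-point integrals are the moments of the area enclosed by a random closed walk with three kinds of steps. Two kinds of steps give the special cubic Hodge integrals, which appear in the Hodge--LUE correspondence of \cite{GGR}.
Our second result is a mirror theorem in all genera for the Gromov--Witten invariants, with a $\lambda_g$ insertion, of every smooth semi-projective toric Calabi--Yau fourfold. For toric Calabi--Yau threefolds it shows that the WKB periods of the quantized mirror curve compute the Nekrasov--Shatashvili limit of refined Gromov--Witten theory, as predicted in \cite{ACDKV}.
\end{abstract}

\maketitle

\section{Introduction and Results}

\subsection{Hodge integrals and areas of lattice walks}

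Let $\Mb_{g,n}$ be the moduli space of stable curves, $\psi_i$ its cotangent line classes, and $\lambda_j$ the Chern classes of the Hodge bundle $\mathbb E$. We write
\be
\Lv(\chi):=\chi^g-\lambda_1\chi^{g-1}+\dots+(-1)^g\lambda_g.
\ee
A product $\Lv(\chi_1)\cdots\Lv(\chi_r)$ is called \emph{Calabi--Yau} if $\chi_1+\dots+\chi_r=0$.

For $r=3$ the integrals of such products are well understood, through the Mari\~no--Vafa formula \cite{LLZ,OP} and through lattice hierarchies of Volterra type \cite{DLYZ,LYZZ}. For the weights $(1,1,-2)$, Gisonni, Grava and Ruzza \cite{GGR} identified their generating function with the partition function of the Laguerre Unitary Ensemble (LUE) at $\alpha=-1/2$, and so related them to monotone Hurwitz numbers. They ask about the $q$-deformation behind these integrals, and about the double ramification hierarchy, whose coefficients involve a further factor $\lambda_g$.

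Little is known in closed form when there are more than three Chern polynomials. The case $r=5$ is of particular interest. According to Brini and Schuler \cite{BS}, it is to the refined topological string what $r=3$ is to the ordinary one. In this paper we solve the case $r=5$ with one vanishing weight, that is, we compute the integrals of
\be\label{Theta}
\Theta_g(\chi):=\Lv(0)\Lv(\chi_1)\Lv(\chi_2)\Lv(\chi_3)\Lv(\chi_4),\qquad \chi_1+\chi_2+\chi_3+\chi_4=0.
\ee

All our formul\ae\ are built from one elementary series. Let $\omega$ be a skew-symmetric $m\times m$ matrix, let $n\in\Z_{\geq0}^m$, and put $|n|=\sum n_i$. Define
\be\label{M}
M(n;\omega):=\frac{n_1!\cdots n_m!}{|n|!}\sum_{(i_1,\dots,i_{|n|})}\exp\Big(\frac12\sum_{a<b}\omega_{i_ai_b}\Big),
\ee
where the sum runs over all words in which each letter $i$ occurs $n_i$ times. If $\omega_{ij}=\det(w_i,w_j)$ for vectors $w_i$ in the plane, the exponent is the signed area swept by the walk with steps $w_{i_1},w_{i_2},\dots$. Each Taylor coefficient of $M$ in $\omega$ is a polynomial in $n$ (Lemma \ref{lemM}), so $M(n;\omega)$ makes sense for arbitrary $n$ as a power series in $\omega$.

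\begin{shaded}
\begin{theorem}\label{thm1}
Let $\omega_{12}=u\chi_3$, $\omega_{23}=u\chi_1$, $\omega_{31}=u\chi_2$. Then
\be\label{main}
1+\sum_{g\geq1}u^{2g}\int_{\Mb_{g,1}}\frac{\Theta_g(\chi)}{1-\psi_1}=M(\chi_1,\chi_2,\chi_3;\omega).
\ee
Equivalently, let $n_1,n_2,n_3$ be positive integers, and let $w_1,w_2,w_3\in\mathbb R^2$ satisfy $\det(w_1,w_2)=n_3$, $\det(w_2,w_3)=n_1$, $\det(w_3,w_1)=n_2$. Let $\mathsf A$ be the signed area enclosed by the closed walk which takes $n_i$ steps $w_i$ in uniformly random order. Then
\be\label{moments}
\int_{\Mb_{g,1}}\frac{\Lv(0)\Lv(n_1)\Lv(n_2)\Lv(n_3)\Lv(-n_1-n_2-n_3)}{1-\psi_1}=\frac{\langle\mathsf A^{2g}\rangle}{(2g)!}.
\ee
\end{theorem}
\end{shaded}

The proof is given in Section \ref{secthm1}, where we also obtain the integrals with any number of marked points (Proposition \ref{proplocal} and Remark \ref{remmulti}).

For comparison, take two letters and $\omega_{12}=u$. Then $M$ is the symmetric Gaussian binomial coefficient in $q=\e^u$, divided by its value at $q=1$. With $N=n_1+n_2$, the one-part Mari\~no--Vafa formula reads
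\be\label{MV}
1+\sum_{g\geq1}(-u^2)^{g}\int_{\Mb_{g,1}}\frac{\Lv(n_1)\Lv(n_2)\Lv(-N)}{1-\psi_1}=\frac{Nu/2}{\sinh(Nu/2)}\,M(n_1,n_2;\omega).
\ee
The case $n_1=n_2=\mu$ is the class studied in \cite{GGR}, and the number of words is then the factor $\binom{2\mu}{\mu}$ in their ELSV-like formula. Thus passing from three to five Chern polynomials amounts to adding a third letter. Areas of walks with three steps have been studied in statistical mechanics, see \cite{OuP}.

Without marked points, the answer collapses to a sum of four powers.

\begin{shaded}
\begin{corollary}\label{cor1}
For all $g\geq2$ we have, in terms of Bernoulli numbers,
\be\label{constant}
\int_{\Mb_g}\Theta_g(\chi)=\frac{B_{2g}B_{2g-2}}{(4g-4)\,(2g)!}\,\chi_1\chi_2\chi_3\chi_4\sum_{i=1}^4\chi_i^{2g-1}.
\ee
\end{corollary}
\end{shaded}

The proof is given in Section \ref{seccor1}. The formula extends the evaluation of $\lambda_g\lambda_{g-1}\lambda_{g-2}$ in \cite{FP00}, which we use to fix the constant. It has the form suggested by M-theory for constant maps to a fivefold \cite{NO,BS}. A similar sum of four terms occurs in Hatsuda's conjecture on the grand potential of three-term operators \cite{Hat16}.

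\begin{remark}
In the double ramification hierarchy of a Hodge class $\Omega$, the coefficient of $u_{xx}^g$ in the first nontrivial Hamiltonian is a multiple of $\int_{\Mb_g}\lambda_g\Omega$ \cite{BDGR,BR}. Together with the leading coefficient, these numbers classify the tau-symmetric deformations of the Riemann hierarchy with nonzero dispersion \cite{HI}. Corollary \ref{cor1} gives them for all quartic Calabi--Yau classes. The cubic classes of \cite{GGR} are not among these, and we do not construct their hierarchy.
\end{remark}

\subsection{A mirror theorem in all genera}\label{secmirrorintro}

Let $Y$ be a smooth semi-projective toric Calabi--Yau fourfold. The primitive generators $v_1,\dots,v_m\in\Z^4$ of the rays of its fan satisfy $\ell(v_i)=1$ for a linear form $\ell$. Let $\T$ be the three-dimensional torus preserving the holomorphic volume form, and let $\K$ be the fraction field of $H^*_\T(\mathrm{pt})$. The equivariant classes $D_i$ of the toric divisors satisfy
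\be\label{eps}
\sum_iD_iv_i=\epsilon,
\ee
where $\epsilon\in\K^4$ is the vector of equivariant parameters and $\ell(\epsilon)=0$. We identify a curve class $d$ with the vector of integers $d_i=D_i\cdot d$, so that $\sum d_iv_i=0$.

For dual bases $\phi_\alpha,\phi^\alpha$ of $H_\T^*(Y)\otimes\K$, define by localization
\be\label{J}
J(\tau,z):=z+\tau+\sum_{g,n,d}\sum_\alpha\frac{u^{2g}Q^d}{n!}\,\phi^\alpha\int_{[\Mb_{g,n+1}(Y,d)]^{\rm vir}}\Lv(0)\,\frac{\mathrm{ev}_0^*\phi_\alpha}{z-\psi_0}\prod_{i=1}^n\mathrm{ev}_i^*\tau .
\ee
Fix any vector $v_*$ with $\ell(v_*)=1$, and set
\be\label{omega}
\omega_{ij}:=u\det(v_*,\epsilon,v_i,v_j).
\ee
Finally, with $D=(D_1,\dots,D_m)$, let
\be\label{I}
I(z):=z\sum_dQ^d\prod_{i=1}^m\frac{\Gamma(1+D_i/z)}{\Gamma(1+D_i/z+d_i)}\;M\Big(\frac Dz+d;\omega\Big).
\ee
Each ratio of Gamma functions is a rational function of $z$, and only effective classes contribute.

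\begin{shaded}
\begin{theorem}\label{thm2}
For every smooth semi-projective toric Calabi--Yau fourfold we have
\be
I(z)=J(\tau,z),
\ee
where the mirror map is
\be\label{tau}
\tau=\sum_{i=1}^mD_i\sum_{\substack{d_i<0\\ d_j\geq0\ (j\neq i)}}(-1)^{d_i+1}\frac{(-d_i-1)!}{\prod_{j\neq i}d_j!}\,M(d;\omega)\,Q^d .
\ee
\end{theorem}
\end{shaded}

The proof is given in Section \ref{secthm2}. At $u=0$ this is the genus zero mirror theorem \cite{Giv,CCIT}. The whole dependence on the genus is therefore carried by the single factor $M$, which is the same series for every $Y$. Theorem \ref{thm1} is the case $Y=\C^4$.

\subsection{Toric threefolds and quantum periods}

Let $X$ be a smooth semi-projective toric Calabi--Yau threefold, and let $w_1,\dots,w_m\in\Z^2$ be the lattice points of its toric polygon. Let $\epsilon_0=-c_1(X)$, computed equivariantly for the full torus of $X$, and define
\be\label{Nd}
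N_d:=\sum_{g\geq0}u^{2g}\int_{[\Mb_g(X,d)]^{\rm vir}}\Lv(0)\Lv(\epsilon_0),\qquad \hbar:=u\epsilon_0 .
\ee
This is the \emph{Nekrasov--Shatashvili limit} \cite{NS} of the refined Gromov--Witten theory of $X$, which is defined in \cite{BS} as the equivariant theory of $X\times\C^2$.

The mirror curve of $X$ is $P=0$, where $P=\sum_ja_j\e^{w_j\cdot(\xi,\eta)}$. Following \cite{MM}, it was predicted in \cite{ACDKV} that the Nekrasov--Shatashvili limit is computed by the WKB periods of the Weyl quantization of $P$. The differential operators which turn classical periods into WKB periods have been computed order by order in examples \cite{HKRS}. We show in Lemma \ref{lemWKB} that for every polygon, and to all orders, one can take the operator
\be\label{Mtheta}
M(\theta;\omega),\qquad \theta_j=a_j\frac{\pa}{\pa a_j},\qquad \omega_{ij}=\hbar\det(w_i,w_j).
\ee
The classical periods are the components of $\sum_da^{D+d}\prod_j\Gamma(1+D_j)/\Gamma(1+D_j+d_j)$, where the $D_j$ are now non-equivariant. Applying \eqref{Mtheta} gives $a^D\varpi$, where $Q^d=a^d$ and
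\be\label{varpi}
\varpi(Q):=\sum_dQ^d\prod_{j=1}^m\frac{\Gamma(1+D_j)}{\Gamma(1+D_j+d_j)}\;M(D+d;\omega)\in H^*(X)[[\hbar,Q]].
\ee
The component $\tau\in H^2(X)$ of $\varpi$ collects the quantum A-periods, and its integrals over compact divisors give the quantum B-periods.

\begin{shaded}
\begin{corollary}\label{cor2}
For every compact toric divisor $S\subset X$ we have
\be\label{NSformula}
\sum_{d\neq0}(S\cdot d)\,N_d\,Q^d\e^{\tau\cdot d}=\int_S\Big(\varpi(Q)-\varpi(0)-\frac{\tau^2}2\Big).
\ee
In particular, if $S\cdot d\neq0$ for some $S$, then $N_d$ depends on $u$ and on the equivariant parameters only through $\hbar$.
\end{corollary}
\end{shaded}

The proof is given in Section \ref{seccor2}. The remaining classes $d$ are covered by the equivariant Theorem \ref{thm2}.

The closest earlier results concern special geometries. Bousseau \cite{Bou} related $\lambda_g$ integrals of $\mathbb P^2$ relative to a cubic to refined sheaf counts, and their holomorphic anomaly equation was proved in \cite{BFGW}. Brini and Schuler \cite{BS} proved their refined correspondence with sheaf counts for the resolved conifold, and in the Nekrasov--Shatashvili limit for local $\mathbb P^2$. An enumerative meaning of the quantum A-period of del Pezzo surfaces was found in \cite{GRZZ}. We know of no earlier proof of \eqref{NSformula} for general $X$. We do not compare with sheaf counts, and our method does not apply when all five weights are nonzero.

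\subsection*{Organization of the paper}
In Section \ref{sectrace} we show that the spectral traces of a quantized curve are generating functions of $\lambda_g$ integrals. In Section \ref{seclocal} we compute these traces for sums of exponentials, and deduce Theorem \ref{thm1} and Corollary \ref{cor1}. In Section \ref{secglobal} we prove Theorem \ref{thm2} and Corollary \ref{cor2}. Appendix \ref{apptable} compares Theorem \ref{thm1} with known values in low genus.

\section{Words, Hodge Integrals and Traces}\label{sectrace}

The main result of this section is Proposition \ref{proptrace}. The insertion of $\lambda_g$ removes the loop term from Mumford's formula, so that Hodge classes act on generating functions by multiplication, as they do in genus zero \cite{CG}. Without further Hodge classes, the $\lambda_g$ formula says that the generating function is a Bohr--Sommerfeld sum. The quantum Birkhoff normal form (see \cite{Sj}) brings spectral traces to this form.

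\subsection{The series $M$}

We write $n^{\underline k}=\prod_in_i(n_i-1)\cdots(n_i-k_i+1)$, and $e_i$ for the standard basis vectors.

\begin{lemma}\label{lemM}
\begin{itemize}
\item[(i)] We have $M(n;\omega)=\sum_{k\in\Z^m_{\geq0}}\mu_k(\omega)\,n^{\underline k}$, where $\mu_k$ is an even power series in $\omega$ of order at least $|k|/2$.
\item[(ii)] If $n_i=0$, or if the $i$-th row of $\omega$ vanishes, the letter $i$ can be omitted. In particular $M(te_i;\omega)=1$ for all $t$, and $M$ has no linear terms in $n$.
\item[(iii)] If $\omega n=0$, then $M(n-e_i;\omega)=M(n;\omega)$ for all $i$.
\end{itemize}
\end{lemma}

\begin{proof}
The $r$-th power of the exponent in \eqref{M} is a linear combination of the numbers of occurrences of subwords of length at most $2r$. A subword with letter multiplicities $k$ occurs on average $\binom{|n|}{|k|}n^{\underline k}/|n|^{\underline{|k|}}=n^{\underline k}/|k|!$ times. Reversing a word changes the sign of the exponent. This proves (i), and (ii) is clear.

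For (iii), first let $n$ have positive integer entries. Since $\omega n=0$, the exponent does not change when the last letter is moved to the front, or when it is deleted. Every word has exactly $n_i$ rotations ending with $i$. So the average over all words equals the average over the words ending with $i$, which is $M(n-e_i;\omega)$. The pairs $(n,\omega)$ with $n\neq0$ and $\omega n=0$ form a vector bundle over $\C^m\setminus\{0\}$, in which those with positive integer $n$ are Zariski dense. The case $n=0$ follows from (ii).
\end{proof}

Let $\star$ be the Moyal product of functions of $\xi,\eta$,
\[
f\star g=f\exp\Big(\frac\hbar2\big(\overleftarrow{\pa_\xi}\overrightarrow{\pa_\eta}-\overleftarrow{\pa_\eta}\overrightarrow{\pa_\xi}\big)\Big)g=fg+\frac\hbar2\{f,g\}+\cdots .
\]
The difference $f\star g-fg$ is a sum of derivatives in $\xi$ and $\eta$.

\begin{lemma}\label{leminverse}
Let $X_i=c_i\e^{L_i}$, where $L_i$ is affine in $\xi,\eta$. Let $P=\sum X_i$ and $\omega_{ij}=\hbar\{L_i,L_j\}$. Then for all $N\in\Z$
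\be\label{power}
P^{\star N}=\sum_k\mu_k(\omega)X^k\frac{\d^{|k|}}{\d P^{|k|}}P^N=M(\theta;\omega)P^N,\qquad \theta_i=c_i\frac\pa{\pa c_i}.
\ee
\end{lemma}

\begin{proof}
For $N\geq0$, expand the left side into words and use $\e^f\star\e^g=\e^{\frac\hbar2\{f,g\}}\e^{f+g}$ for affine $f,g$. Call the right side $P_N$. At each order in $\hbar$, the expression $P^{-N}(P_N\star P-P_{N+1})$ is a polynomial in $N$. It vanishes for $N\geq0$, hence for all $N$.
\end{proof}

\subsection{Generating functions of $\lambda_g$ integrals}

Let $R$ be a complete local ring with maximal ideal $\m$. Consider classes $\Omega_g$ with coefficients in $R$, such that $\Omega_0=1$ and $\Omega_g\to0$ in the $\m$-adic topology. For $t(z)=\sum_{k\geq0}t_kz^k$ with $t_k\in\m$, put
\be\label{calJ}
\mathcal J(t):=z+t(-z)+\sum_{2g-1+n>0}\frac1{n!}\int_{\Mb_{g,n+1}}\frac{\Omega_g}{z-\psi_0}\prod_{i=1}^nt(\psi_i).
\ee
Modulo each power of $\m$ this is a Laurent series in $z$. We denote by $\cL(\Omega_g)$ the set of all series \eqref{calJ}. An element of $\cL(\Omega_g)$ is determined by its part regular at $z=0$.

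We need two known results. The first is the $\lambda_g$ formula \cite{FP03}: for $k_1+\dots+k_n=2g-3+n$,
\be\label{lambdag}
\int_{\Mb_{g,n}}\lambda_g\prod_i\psi_i^{k_i}=\binom{2g-3+n}{k_1,\dots,k_n}b_g,\qquad \sum_{g\geq0}b_gt^{2g}=\frac{t/2}{\sin(t/2)}.
\ee
The second is Mumford's formula \cite{Mum}. The classes $\mathrm{ch}_r(\mathbb E)$ vanish for even $r>0$, and for odd $r$
\be\label{mumford}
\mathrm{ch}_r(\mathbb E)=\frac{B_{r+1}}{(r+1)!}\Big(\kappa_r-\sum_i\psi_i^r+\frac12\sum_\iota\iota_*\sum_{a+b=r-1}(-1)^a\psi^a\psi'^b\Big),
\ee
where $\iota$ runs over the boundary gluing maps.

\begin{lemma}\label{lemBS}
Let $T(x)=\sum t_kx^k/k!$ be a polynomial modulo each power of $\m$. Let $x(y)$ solve $x=y+T(x)$, and let $\phi(y)=\e^{x(y)/z}$. For $\Omega_g=\hbar^{2g}\lambda_g$ we have
\be\label{BS}
\mathcal J(t)=\int_{-\infty}^0\phi(y)\d y+\sum_{g\geq1}b_g\hbar^{2g}\phi^{(2g-1)}(0),
\ee
where the integral is taken order by order, for $z>0$.
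\end{lemma}

\begin{proof}
Lagrange inversion gives $\phi=\e^{y/z}+\sum_{n\geq1}\frac1{n!}\pa_y^{n-1}\big(z^{-1}\e^{y/z}T(y)^n\big)$. The terms $n=0,1$ of the integral give $z+t(-z)$. Every other term in \eqref{BS} is
\[
\frac{b_g\hbar^{2g}}{n!}\,\pa_y^{2g-2+n}\big(z^{-1}\e^{y/z}T(y)^n\big)\big|_{y=0}.
\]
By \eqref{lambdag} this is the term $(g,n)$ of \eqref{calJ}.
\end{proof}

\begin{lemma}\label{lemMumford}
Let $s_1,s_3,\ldots\in\m$ tend to zero. Then
\be
\cL\Big(\hbar^{2g}\lambda_g\,\e^{\sum s_r\mathrm{ch}_r(\mathbb E)}\Big)=\exp\Big(-\sum_r\frac{B_{r+1}}{(r+1)!}s_rz^r\Big)\,\cL(\hbar^{2g}\lambda_g).
\ee
\end{lemma}

\begin{proof}
Let $F=\sum\frac1{n!}\int_{\Mb_{g,n}}\Omega_g\prod t(\psi_i)$, where $\Omega_g$ is the class on the left. Put $p_k=\pa F/\pa t_k$ and $\tilde t_k=t_k-\delta_{k,1}$, so that $\mathcal J=\sum\tilde t_k(-z)^k+\sum p_kz^{-k-1}$. The class $\Omega_g$ vanishes on the non-separating boundary divisor and is multiplicative on the other ones. Hence \eqref{mumford} gives the Hamilton--Jacobi equation
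\[
\frac{\pa F}{\pa s_r}=\beta_r\Big(-\sum_k\tilde t_kp_{k+r}+\frac12\sum_{a+b=r-1}(-1)^ap_ap_b\Big),\qquad\beta_r=\frac{B_{r+1}}{(r+1)!}.
\]
Its characteristics are $\dot t_j=\beta_r\big(\tilde t_{j-r}-(-1)^jp_{r-1-j}\big)$ and $\dot p_k=-\beta_rp_{k+r}$, where terms with a negative index are zero. Together these say that $\dot{\mathcal J}=-\beta_rz^r\mathcal J$.
\end{proof}

\subsection{Spectral traces}

Let $R$ be a ring of formal power series over $\C$ in $\hbar$ and finitely many other variables. Let $x$ be a variable which is central for $\star$, and put $\rho=(\xi^2+\eta^2)/2$. We denote by $\cO$ the ring of power series in the variables of $R$ with coefficients in $\C[x,\xi,\eta]$. The ring $\cO'$ is defined in the same way, with coefficients in $\C[x,\xi,\eta,(x+\rho)^{-1}]$. For $f\in\cO'$ and $z>0$ set
\be\label{Tr}
\Tr f:=\frac1{2\pi}\int_{\mathbb R^2}\Big(\res_{x=-\rho}\e^{x/z}f\,\d x\Big)\d\xi\,\d\eta .
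\ee
Each coefficient is a Gaussian integral, and is a Laurent polynomial in $z$. The functional $\Tr$ vanishes on $\cO$, and
\be\label{parts}
\Tr\pa_\xi f=\Tr\pa_\eta f=0,\qquad\Tr\pa_xf=-z^{-1}\Tr f,\qquad\Tr(f\star g)=\Tr(fg).
\ee

\begin{proposition}\label{proptrace}
Let $P\in\cO$ be congruent to $x+\rho$ modulo $\m$. Then
\be
\zeta_P:=\Tr\big(P^{\star-1}\star\pa_xP\big)\in\cL(\hbar^{2g}\lambda_g).
\ee
\end{proposition}

\begin{proof}
Two operations leave $\zeta_P$ unchanged. The first is $P\mapsto(1+b)\star P$ with $b\in\m\cO$; it adds to $\zeta_P$ the trace of $(1+b)^{\star-1}\star\pa_xb\in\cO$, which is zero. The second is the automorphism $\exp(\hbar^{-1}[K,\cdot]_\star)$, where $K\in\m\cO$ does not depend on $x$; it commutes with $\pa_x$ and preserves $\Tr$.

Every polynomial in $x,\xi,\eta$ can be written as
\[
b\,(x+\rho)+\{K,\rho\}+c(x),\qquad K=K(\xi,\eta).
\]
To see this, divide by $x+\rho$. The remainder is a polynomial in $\xi,\eta$. Up to a term $\{K,\rho\}$ it equals its average under rotations, which is a polynomial in $\rho$, and $\rho\equiv-x$ modulo $x+\rho$. Applying the two operations at each order in $\m$, we may therefore assume that $P=y(x)+\rho$, where $y(x)=x-T(x)$ and $T$ is as in Lemma \ref{lemBS}.

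Changing variable in the residue, we get
\be\label{normal}
\zeta_P=\frac1{2\pi}\int_{\mathbb R^2}\Big(\res_{y=-\rho}\phi(y)\,(y+\rho)^{\star-1}\d y\Big)\d\xi\,\d\eta,\qquad\phi(y)=\e^{x(y)/z}.
\ee
Suppose that $\phi$ is replaced by $\e^{\sigma y}$. The residue $E(\sigma)$ then solves $\pa_\sigma E+\rho\star E=0$ with $E(0)=1$. Since $\rho\star f(\rho)=\rho f+\frac{\hbar^2}4(\rho f''+f')$, we find Mehler's formula
\[
E=\frac{\exp\big(-\frac{2\rho}\hbar\tan\frac{\hbar\sigma}2\big)}{\cos\frac{\hbar\sigma}2},\qquad\frac1{2\pi}\int E\,\d\xi\,\d\eta=\frac{\hbar}{2\sin\frac{\hbar\sigma}2}=\sum_{g\geq0}b_g\hbar^{2g}\sigma^{2g-1}.
\]
So the right sides of \eqref{normal} and \eqref{BS} agree for $\phi=\e^{\sigma y}$. Differentiating in $\sigma$, they agree whenever $\phi$ is a polynomial times $\e^{y/z}$. Our $\phi$ has this form at each order in $\m$, and Lemma \ref{lemBS} concludes the proof.
\end{proof}

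\section{Proof of Theorem \ref{thm1} and Corollary \ref{cor1}}\label{seclocal}

\subsection{Traces of sums of exponentials}\label{secthm1}

We prove a more general statement, which is also the local input for Theorem \ref{thm2}. Its simplest case is the spectral zeta function of a three-term operator. Hatsuda \cite{Hat15,Hat16} computed the first orders of such zeta functions, and found ratios of Gamma functions with polynomial corrections.

Let $v_1,\dots,v_4$ be a basis of $\Z^4$, and let $\ell$ be the sum of the coordinates in this basis. Let $v_j=\sum_{i=1}^4v_j^iv_i$, for $5\leq j\leq m$, be any integer vectors with $\ell(v_j)=1$. Put $\epsilon=\sum_{i=1}^4\chi_iv_i$, where $\sum\chi_i=0$, and define $\omega$ by \eqref{omega}. For $d=(d_5,\dots,d_m)\in\Z_{\geq0}^{m-4}$ define $n=n(d)$ by
\be\label{nd}
n_j=d_j\quad(j\geq5),\qquad\sum_{i=1}^mn_iv_i=\frac\epsilon z .
\ee
Note that $\omega n=0$. Finally set
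\be\label{Ilocal}
I_d:=\prod_{j=5}^m\frac{q_j^{d_j}}{d_j!}\prod_{i=1}^4\frac{\Gamma(1+\chi_i/z)}{\Gamma(1+n_i)},\qquad I_\chi:=z\sum_dI_d\,M(n(d);\omega).
\ee

\begin{proposition}\label{proplocal}
The Laurent expansion of $I_\chi$ at $z=0$ belongs to $\cL(u^{2g}\Theta_g(\chi))$, over the ring $\C(\chi)[[u,q]]$.
\end{proposition}

\begin{proof}
The claim is a family of identities, one for each monomial $u^aq^dz^{-k}$, between Laurent polynomials in $\chi$. They are polynomial in $v_*$. It is therefore enough to prove them for a constant vector $v_*$ and for
\be\label{subst}
\chi=\delta^{-2}(-a_1,-a_2,-a_3,1),\qquad u=\frac{\hbar\delta^4}{\sqrt{a_1a_2a_3}},\qquad q_j=\tilde q_j\prod_{i=1}^4(-\chi_i)^{-v_j^i},
\ee
where $a_i>0$ and $a_1+a_2+a_3=1$. We take $R=\C[[\hbar,\delta,\tilde q]]$. In intermediate steps we allow finitely many negative powers of $\delta$ at each order in $\hbar,\tilde q$.

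\emph{Step 1: the Hodge classes.} We have $\hbar^2=-u^2\chi_1\chi_2\chi_3\chi_4$, and
\[
\Lv(\chi_i)=\chi_i^g\exp\Big(-\sum_{r\text{ odd}}(r-1)!\,\chi_i^{-r}\mathrm{ch}_r(\mathbb E)\Big).
\]
Hence Lemma \ref{lemMumford} gives
\be\label{Delta}
\cL(u^{2g}\Theta_g)=\Delta\,\cL(\hbar^{2g}\lambda_g),\qquad\Delta=\prod_{i=1}^4\Gamma^*\Big(\frac{\chi_i}z\Big),\qquad\log\Gamma^*(s)=\sum_{r\text{ odd}}\frac{B_{r+1}}{r(r+1)s^r}.
\ee
Here $\Gamma^*$ is the Stirling series, and $\Gamma^*(-s)=1/\Gamma^*(s)$. By Proposition \ref{proptrace}, it suffices to find $P$ with $\zeta_P=I_\chi/\Delta$.

\emph{Step 2: the operator.} Complete the column $(\sqrt{a_i})_{i\leq3}$ to a real orthogonal matrix. The other two columns give real linear forms $l_1,l_2,l_3$ in $\xi,\eta$ with
\[
\sum a_il_i=0,\qquad\sum a_il_i^2=\xi^2+\eta^2,\qquad\{l_1,l_2\}=\pm\frac{a_3}{\sqrt{a_1a_2a_3}}.
\]
Define a linear map $L$ from vectors to linear forms in $x,\xi,\eta$ by $L(v_*)=0$ and $L(v_i-v_4)=\delta^2x+\delta l_i$ for $i\leq3$. Then
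\be\label{Leps}
L(\epsilon)=-x.
\ee
The skew forms $\hbar\{L(v),L(v')\}$ and $u\det(v_*,\epsilon,v,v')$ both have $v_*$ and $\epsilon$ in their kernel, so they are proportional. On the pair $(v_1-v_4,v_2-v_4)$ both take the value $\pm u\chi_3$. So they agree up to a sign, which is irrelevant because $M$ is even. Put
\[
X_i=-\chi_i\e^{L(v_i)}\quad(i\leq4),\qquad X_j=\tilde q_j\e^{L(v_j)}=q_j\prod_{i=1}^4X_i^{v_j^i}\quad(j\geq5),
\]
and let $P=\sum_{i=1}^mX_i$ and $P_0=\sum_{i=1}^4X_i$. Then
\be\label{P0}
P_0=\e^{L(v_4)}\,\frac{\e^{\delta^2(x+H)}-1}{\delta^2},\qquad H=\delta^{-2}\log\sum_{i=1}^3a_i\e^{\delta l_i}=\rho+O(\delta).
\ee
Thus $P\in\cO$ and $P\equiv x+\rho$ modulo $\m$.

\emph{Step 3: classical traces.} For $k\in\Z^4$ with $|k|\geq1$, let $f_k=X^k\log^{(|k|)}(P_0)$, where $\log^{(r)}$ is the $r$-th derivative of the logarithm. This function is homogeneous of degree zero in $X_1,\dots,X_4$, and
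\[
X_i\frac{\pa f_k}{\pa X_i}=k_if_k+f_{k+e_i}.
\]
On functions of degree zero, $X_i\,\pa/\pa X_i$ acts as a constant vector field in $x,\xi,\eta$. By \eqref{Leps} its $x$-component is $-\chi_i$. Hence \eqref{parts} gives $\Tr f_{k+e_i}=(\chi_i/z-k_i)\Tr f_k$. It follows that
\be\label{fk}
\Tr f_k=C\prod_{i=1}^4\frac{\Gamma(1+\chi_i/z)}{\Gamma(1+\chi_i/z-k_i)},
\ee
where $C$ does not depend on $k$.

To find $C$ we compute $\Tr(\pa_xP_0/P_0)$ in two ways. By \eqref{fk} and \eqref{Leps} it equals $\sum_i\pa_xL(v_i)\Tr f_{e_i}=-C/z$. By \eqref{P0} it is the termwise integral $\frac1{2\pi}\int\e^{-H/z}\d\xi\,\d\eta$. The function $H$ is convex with a nondegenerate minimum at the origin, so by Laplace's method this series is the asymptotic expansion of the actual integral as $\delta\to0$. In the variables $a_i\e^{\delta l_i}/\sum_ja_j\e^{\delta l_j}$, which range over a triangle, the latter is a Dirichlet integral:
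\[
\int_{\mathbb R^2}\e^{-H/z}\d\xi\,\d\eta=\frac{\mathrm{const}}{\delta^2}\,\frac{\prod_{i=1}^3a_i^{-a_i\sigma}\,\Gamma(a_i\sigma)}{\Gamma(\sigma)},\qquad\sigma=\frac1{\delta^2z}.
\]
By Stirling's formula its expansion is a constant multiple of $z/\Delta$. The constant is fixed by $\frac1{2\pi}\int\e^{-\rho/z}\d\xi\,\d\eta=z$. Therefore
\be\label{C}
C=-z^2/\Delta .
\ee

Now let $k\in\Z^m_{\geq0}$ with $|k|\geq1$. Expand $\log^{(|k|)}(P)$ in powers of $X_5,\dots,X_m$, and let $d_j$ be the total exponent of $X_j$ in $X^k\log^{(|k|)}(P)$. Each term is then a multiple of one of the functions in \eqref{fk}, and we obtain
\be\label{classical}
\Tr\big(X^k\log^{(|k|)}(P)\big)=C\sum_dI_d\;n(d)^{\underline k}.
\ee

\emph{Step 4: the quantum trace.} Lemma \ref{leminverse} gives
\[
X_iP^{\star-1}=\sum_k\mu_k(\omega)X^{k+e_i}\log^{(|k|+1)}(P).
\]
Since $n^{\underline{k+e_i}}=n_i(n-e_i)^{\underline k}$, formula \eqref{classical} and Lemma \ref{lemM}(iii) give
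\[
\Tr(X_iP^{\star-1})=C\sum_dI_d\,n_i\,M(n-e_i;\omega)=C\sum_dI_d\,n_i\,M(n;\omega).
\]
Multiply by the constant $\pa_xL(v_i)$ and sum over $i$. By \eqref{parts}, the left side becomes $\zeta_P$. By \eqref{nd} and \eqref{Leps}, we have $\sum_in_i\pa_xL(v_i)=-1/z$. With \eqref{C} we conclude that $\zeta_P=I_\chi/\Delta$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm1}}]
Take $m=4$, so that $I_\chi=zM(\chi/z;\omega)$. By Lemma \ref{lemM}(ii) this is $z$ plus negative powers of $z$. It is therefore the element of $\cL(u^{2g}\Theta_g)$ with $t=0$:
\be\label{allgauge}
M\Big(\frac\chi z;\omega\Big)=1+\sum_{g\geq1}u^{2g}\int_{\Mb_{g,1}}\frac{\Theta_g(\chi)}{z(z-\psi_1)}.
\ee
This holds for every $v_*$. For $v_*=v_4$ the fourth row of $\omega$ vanishes, and $(\omega_{12},\omega_{23},\omega_{31})=\pm u(\chi_3,\chi_1,\chi_2)$. Setting $z=1$ gives \eqref{main}. Formula \eqref{moments} is the case of positive integer weights, and it implies \eqref{main} by polynomiality.
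\end{proof}

\begin{remark}\label{remmulti}
Proposition \ref{proplocal} determines all the integrals $\int_{\Mb_{g,n}}\Theta_g\prod\psi_i^{k_i}$. Take as additional vectors $(k+1)v_2-kv_1$ for $0\leq k\leq K$. At $u=0$, the terms of $I_\chi$ which are linear in $q$ have coefficients
\[
\frac{\chi_2(\chi_2-z)\cdots(\chi_2-kz)}{(\chi_1+z)\cdots(\chi_1+kz)},
\]
and these form a basis of the power series in $z$ modulo $z^{K+1}$. So the $q$'s can be expressed through $t_0,\dots,t_K$ by inverting a formal change of variables. For given $g$ and $n$ it suffices to take $K=3g-3+n$.
\end{remark}

\subsection{Proof of Corollary \ref{cor1}}\label{seccor1}

The freedom in the choice of $v_*$ in \eqref{allgauge} yields a five-term relation, which we then solve. Fix $g\geq2$. Since $\lambda_g^2=0$, we can write
\[
(2g-2)\int_{\Mb_g}\Theta_g(\chi)=\chi_1\chi_2\chi_3\chi_4\,f(\chi),
\]
where $f$ is a symmetric polynomial of degree $2g-1$ on the hyperplane $\sum\chi_i=0$. By the dilaton equation, the left side is the coefficient of $u^{2g}z^{-3}$ in \eqref{allgauge}.

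Take generic points $w_1,\dots,w_4\in\C^2$, and let $w_0=0$. Put $\omega_{ij}=\det(w_i,w_j)$ and
\[
[ijk]=\omega_{ij}+\omega_{jk}+\omega_{ki},\qquad f_{ijkl}=f\big([jkl],-[ikl],[ijl],-[ijk]\big).
\]
The vector $\chi=([234],-[134],[124],-[123])$ satisfies $\sum\chi_i=0$ and $\sum\chi_iw_i=0$. Choose $v_*$ in the kernel of the map $v_i\mapsto w_i$. Then the matrix \eqref{omega} is $\pm u\omega$, by the same comparison of skew forms as in Step 2.

By Lemma \ref{lemM}, the part of $M(n;\omega)$ of degree $2g$ in $\omega$ and of degree $3$ in $n$ has the form
\be\label{cubic}
\gamma\sum_{i<j}\omega_{ij}^{2g}\,n_in_j(n_i+n_j)+\sum_{i<j<k}c_{ijk}\,n_in_jn_k .
\ee
Here $\gamma$ is a constant and $c_{ijk}$ is a universal polynomial in $\omega_{ij},\omega_{jk},\omega_{ki}$. At $n=\chi$, the expression \eqref{cubic} equals $\chi_1\chi_2\chi_3\chi_4f_{1234}$. The special case $w_4=0$ of this equality determines the universal polynomial:
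\[
c_{ijk}=-[ijk]\Big(f_{ijk0}+\gamma\big(\omega_{ij}^{2g-1}+\omega_{jk}^{2g-1}+\omega_{ki}^{2g-1}\big)\Big)+\gamma\big(\omega_{ij}^{2g}+\omega_{jk}^{2g}+\omega_{ki}^{2g}\big).
\]
Substitute this into the general case. The terms $\gamma\omega_{ij}^{2g}$ cancel because $\sum\chi_i=0$. The terms $\gamma\omega_{ij}^{2g-1}$ cancel in pairs, because $[ijk]\chi_i\chi_j\chi_k=\pm\chi_1\chi_2\chi_3\chi_4$ with alternating signs. What remains is
\be\label{fiveterm}
f_{1234}=f_{1230}-f_{1240}+f_{1340}-f_{2340}.
\ee
The power sum $\sum\chi_i^{2g-1}$ also satisfies \eqref{fiveterm}, since it is the coboundary of $[ijk]^{2g-1}$.

Write $f(a,b,c)$ for $f(a,b,c,-a-b-c)$. As $f$ is odd and symmetric, we have $f(a,0,0)=0$, and
\[
f(a,b,c)=\kappa\,a^{2g-2}(b+c)+\text{terms of higher order in }b,c
\]
for a constant $\kappa$. For the power sum, $\kappa=-(2g-1)$. We claim that a solution of \eqref{fiveterm} with $\kappa=0$ vanishes. Take $w_4=tw_1$ and $(a,b,c)=(\omega_{23},\omega_{31},\omega_{12})$. Then \eqref{fiveterm} reads
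\[
f\big(a+tb+tc,(1-t)b,(1-t)c\big)=f(a,b,c)-f(-tc,0,c)+f(tb,0,-b)-f(tb,tc,a).
\]
If $\kappa=0$, the last three terms are $O(t^2)$. Hence $f$ is annihilated by $(b+c)\pa_a-b\pa_b-c\pa_c$. Following this vector field, we get $f(a,b,c)=f(a+b+c,0,0)=0$, as claimed. So our $f$ is $-\kappa/(2g-1)$ times the power sum.

Finally, Mumford's relation $\Lv(a)\Lv(-a)=(-1)^ga^{2g}$ shows that, to lowest order in $b$ and $c$, the integral of $\Theta_g$ is $-a^{2g}bc(b+c)\int\lambda_g\lambda_{g-1}\lambda_{g-2}$. Therefore, by \cite{FP00},
\[
\frac\kappa{2g-2}=\int_{\Mb_g}\lambda_g\lambda_{g-1}\lambda_{g-2}=\frac1{2\,(2g-2)!}\,\frac{|B_{2g-2}|}{2g-2}\,\frac{|B_{2g}|}{2g}.
\]
Since $B_{2g}B_{2g-2}<0$, this gives \eqref{constant}.\qed

\section{The Mirror Theorem}\label{secglobal}

\subsection{Proof of Theorem \ref{thm2}}\label{secthm2}

We use the notation of Section \ref{secmirrorintro}, and we write $F_p$ for the restriction of a class $F$ to a fixed point $p$. The tangent weights $\chi(p)$ are the restrictions of the four divisors through $p$. The only linear relation among them is that their sum vanishes. In particular they are pairwise independent, so that $\T$ has the same fixed points and one-dimensional orbits as the full torus.

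The next lemma is the analogue of the characterization of the genus zero $J$-function in \cite{Giv,Bro,CCIT}, and it is proved by the same method.

\begin{lemma}\label{lemchar}
Let $\tau$ be a class with coefficients in $\K[[u,Q]]$ which vanishes at $u=Q=0$. Then $J(\tau,z)$ is the only series $F$ in $u,Q$, with coefficients rational in $z$ and with $F|_{u=Q=0}=z$, which has the following properties.
\begin{itemize}
\item[(a)] $F=z+\tau+O(1/z)$ as $z\to\infty$.
\item[(b)] The finite nonzero poles of $F_p$ are simple. They lie at the points $z=-\chi/k$, where $k\geq1$ and $\chi$ is the tangent weight at $p$ of a compact invariant curve. If this curve has class $\beta$ and joins $p$ to $p'$, then
\be\label{recursion}
\res_{z=-\chi/k}F_p\,\d z=Q^{k\beta}\,C_{p,p',k}\,F_{p'}(-\chi/k),
\ee
where $C_{p,p',k}\in\K$ is the same constant as in genus zero.
\item[(c)] The Laurent expansion of $F_p$ at $z=0$ belongs to $\cL\big(u^{2g}\Theta_g(\chi(p))\big)$.
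\end{itemize}
\end{lemma}

\begin{proof}
Apply virtual localization \cite{GP} to \eqref{J}. The fixed loci are indexed by decorated graphs. If the graph contains a cycle, the Hodge bundle has an equivariantly trivial quotient on the fixed locus, and $\Lv(0)$ vanishes. On a tree, $\Lv(0)$ is the product of the corresponding classes of the vertices. So $J_p$ is a sum over trees, with the same edge and node factors as in genus zero. The only change is that a stable vertex over $p$ may have any genus $g$, and then carries the class $u^{2g}\Theta_g(\chi(p))$.

Consider first the trees in which the marked point $0$ is at the end of an edge, on no contracted component. If this edge has degree $k$ and weight $\chi$, then $\psi_0=-\chi/k$. Removing the edge leaves a term of $J_{p'}$ evaluated at $z=-\chi/k$. Together with $\tau_p$, these trees therefore contribute
\be\label{tp}
t_p(-z):=\tau_p+\sum_{p',k}\frac{Q^{k\beta}C_{p,p',k}}{z+\chi/k}\,J_{p'}(\tau,-\chi/k).
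\ee
In all other trees the marked point $0$ lies on a contracted component. Each of the other special points of this component is either a marked point or a node leading to a subtree. Summing over these possibilities inserts $t_p(\psi)$ at that point. Hence $J_p$ is the series \eqref{calJ} with $t=t_p$ and $\Omega_g=u^{2g}\Theta_g(\chi(p))$. This proves (a), (b) and (c).

For uniqueness, argue by induction on the order in $u,Q$. Since $\beta\neq0$, property (b) gives the principal parts at the nonzero poles in terms of lower orders. Together with (a), this determines the part of $F_p$ which is regular at $z=0$. Then (c) determines the principal part at $z=0$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm2}}]
We check the three properties for $I$.

(a) The term $d=0$ of \eqref{I} is $z+O(1/z)$, by Lemma \ref{lemM}(ii). If $d\neq0$, some $d_i$ is negative, because $\sum d_i=0$. Each negative $d_i$ produces a factor $D_i/z$, and all other factors are bounded at infinity. So $I=z+\tau+O(1/z)$, with $\tau$ as in \eqref{tau}.

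(b) At $u=0$ we have $I=J(\tau,z)$ by the genus zero mirror theorem \cite{Giv,CCIT}. It is stated there for the full torus. It specializes to $\T$, since no denominator in the localization formula vanishes. So (b) holds at $u=0$. Comparing powers of $Q$, it relates the residue of the term $d$ of $I_p$ to the term $d-k\beta$ of $I_{p'}$.

For general $u$ these two terms are multiplied by the respective factors $M$, which have no finite nonzero poles. We have $D_i|_p-D_i|_{p'}=(D_i\cdot\beta)\chi$. Hence at $z=-\chi/k$
\[
\frac{D|_p}z+d=\frac{D|_{p'}}z+d-k\beta .
\]
The matrix $\omega$ does not depend on the fixed point. So the two factors $M$ are equal, and (b) holds for all $u$.

(c) Number the rays so that $v_1,\dots,v_4$ span the cone of $p$. For $j\geq5$ we have $D_j|_p=0$, so only classes with $d_j\geq0$ contribute to $I_p$. These are the nonnegative integer combinations of the effective classes $\beta_5,\dots,\beta_m$ dual to $D_5,\dots,D_m$. By \eqref{eps}, the vector $n=D|_p/z+d$ satisfies \eqref{nd}. Thus $I_p$ is the series \eqref{Ilocal} with $q_j=Q^{\beta_j}$, and (c) is Proposition \ref{proplocal}.
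\end{proof}

\subsection{WKB periods and proof of Corollary \ref{cor2}}\label{seccor2}

We first justify the description of \eqref{Mtheta} given in the introduction. Let $P=\sum X_j$ with $X_j=a_j\e^{w_j\cdot(\xi,\eta)}$. Let $\gamma$ be a loop on the curve $\{P=0\}\subset(\C^*)^2$ along which $\pa_\eta P\neq0$, and let $\eta=y_0(\xi)$ be the corresponding branch. Dividing order by order in $\hbar$, we can write uniquely near $\gamma$
\[
P=B\star(\eta-y(\xi)),\qquad y=y_0+O(\hbar),
\]
with $B$ holomorphic and invertible. When $\eta$ acts as $-\hbar\pa_\xi$, the function $\exp(-\hbar^{-1}\int y\,\d\xi)$ is the WKB solution of the quantized curve. The WKB periods are the integrals of $y\,\d\xi$. They are multivalued, and we compare their derivatives.

\begin{lemma}\label{lemWKB}
With $\theta$ and $\omega$ as in \eqref{Mtheta}, we have for every $j$
\be
\oint_\gamma\theta_jy\,\d\xi=M(\theta;\omega)\oint_\gamma\theta_jy_0\,\d\xi .
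\ee
\end{lemma}

\begin{proof}
Let $\Tr_\gamma f=\oint_\gamma\d\xi\res_{\eta=y_0}f\,\d\eta$. This functional vanishes on holomorphic functions and on derivatives, and so $\Tr_\gamma(f\star g)=\Tr_\gamma(fg)$. The factor $B$ drops out of $\Tr_\gamma(P^{\star-1}\star\theta_jP)$, as in the proof of Proposition \ref{proptrace}. Expanding at $\eta=\infty$ shows that $(\eta-y)^{\star-1}$ has residue $1$. Hence, by Lemma \ref{leminverse},
\[
-\oint_\gamma\theta_jy\,\d\xi=\Tr_\gamma(X_jP^{\star-1})=M(\theta-e_j;\omega)\Tr_\gamma\frac{X_j}P=-M(\theta-e_j;\omega)\oint_\gamma\theta_jy_0\,\d\xi .
\]
The two components of $\sum_iw_i\theta_i$ act on $X_j/P$ as $\pa_\xi$ and $\pa_\eta$, so they annihilate its trace. By Lemma \ref{lemM}(iii), each coefficient of $M(n-e_j;\omega)-M(n;\omega)$ lies in the ideal generated by the two components of $\sum_iw_in_i$. We may therefore replace $\theta-e_j$ by $\theta$.
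\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cor2}}]
Apply Theorem \ref{thm2} to $Y=X\times\C$. Its rays are $v_j=(w_j,1,0)$ and $v_0=(0,0,0,1)$. The torus $\T$ is the full torus of $X$, and $D_0=\epsilon_0$. Choose $v_*=(0,0,1,0)$. Then $\omega_{ij}=\pm\hbar\det(w_i,w_j)$ for $i,j\geq1$, with a common sign. We integrate over $S$ the coefficients of $z^{-1}$ on the two sides of $I=J$.

In $I$, this coefficient is a quadratic form in $D_0,\dots,D_m$. Since $S$ is a compact surface, $\int_SD_0D_j=0$, and $\int_SD_iD_j$ is the non-equivariant intersection number. So we may set $D_0=0$. As $d_0=0$, the letter $0$ then drops out by Lemma \ref{lemM}(ii), and the result is $\int_S\varpi(Q)$. For the same reason, \eqref{tau} reduces to the component of $\varpi$ in $H^2(X)$.

For $J$, the divisor equation says that $J(\tau,z)$ is obtained from $\e^{\tau/z}J(0,z)$ by replacing $Q^d$ with $Q^d\e^{\tau\cdot d}$. The virtual class for $Y$ is that for $X$ multiplied by $\Lv(\epsilon_0)/\epsilon_0$, and the factor $1/\epsilon_0$ is absorbed by the dual basis. Using the divisor equation again for the insertion of $S$, we obtain
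\[
\int_S\frac{\tau^2}2+A+\sum_{d\neq0}(S\cdot d)N_dQ^d\e^{\tau\cdot d},
\]
where $A$ is the contribution of constant maps. Setting $Q=0$ shows that $A=\int_S\varpi(0)$.
\end{proof}

\begin{example}
For local $\mathbb P^2$ we have $\omega_{12}=\omega_{23}=\omega_{31}=\hbar$, and the letter of the interior point drops out. Put $\mathsf m(t)=M(t,t,t;\omega)$, and let $H$ be the hyperplane class. The coefficient of $Q$ in \eqref{varpi} is
\[
-\frac{3H(1+3H)(2+3H)}{(1+H)^3}\,\mathsf m(1+H),
\]
so \eqref{NSformula} gives $N_1=3\mathsf m(1)+2\mathsf m'(1)$. Summing over the positions of the letters $2$ and $3$, we find
\[
(n+1)(n+2)M(n,1,1;\omega)=\frac{\cosh(n+\frac12)\hbar-\cosh\frac\hbar2}{2\sinh^2\frac\hbar2}+2(n+1)\cosh\frac\hbar2 .
\]
By symmetry, $\mathsf m'(1)=3\,\pa_nM(n,1,1;\omega)|_{n=1}$. Hence
\[
N_1=\frac{\hbar\sinh\frac{3\hbar}2}{2\sinh^2\frac\hbar2}=3+\frac78\hbar^2+\cdots,
\]
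which is the known value \cite{ACDKV,BFGW}.
\end{example}

\appendix

\section{Numerical Tables}\label{apptable}

Put $\Pi=\chi_1\chi_2\chi_3\chi_4$ and $\pi_k=\sum_i\chi_i^{-k}$. The known Hodge integrals in low genus (see \cite{Fab,FP00}) give the following values of $\int_{\Mb_{g,1}}\Theta_g/(1-\psi_1)$ for $g=1,2,3$:
\[
-\frac\Pi{24},\qquad\frac{\Pi^2(7-2\pi_1)}{5760},\qquad-\frac{\Pi^3\big(93-82\pi_1+24\pi_1^2-\frac83(\pi_1^3-\pi_3)\big)}{2903040}.
\]
They agree with the coefficients of $u^{2g}$ in the generating functions of the area below.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{|c|c|c|c|c|}
\hline (n_1,n_2,n_3)&\langle\e^{u\mathsf A}\rangle&g=1&g=2&g=3\\
\hline (1,1,1)&\cosh(u/2)&1/8&1/384&1/46080\\
\hline (2,1,1)&(1+2\cosh u)/3&1/3&1/36&1/1080\\
\hline (2,2,1)&(1+\cosh u+\cosh2u)/3&5/6&17/72&13/432\\
\hline (2,2,2)&(6+7\cosh2u+2\cosh4u)/15&2&26/15&4/5\\
\hline
\end{array}
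\]

\end{document}
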